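\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\setenumerate{label={\rm(\alph*)}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\ww}{\mathbf w}
\newcommand{\jj}{\mathbf j}
\newcommand{\bb}{\mathbf b}
\newcommand{\nn}{\mathbf n}
\newcommand{\ee}{\mathbf e}
\newcommand{\NN}{\mathbf N}
\newcommand{\GG}{\mathbf G}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sh}{\mathcal S}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\sgn}{sgn}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
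\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Regularity of Three-Dimensional Vortex Sheets]{Measure Vorticities, the Regularity of\\ Three-Dimensional Vortex Sheets\\ and the Heisenberg Fan}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study three-dimensional Euler flows whose vorticity is a measure carried by a moving surface of class $\mathrm C^{2,\alpha}$. In the plane, theorems of Lebeau and Wu show that the Kelvin--Helmholtz instability forces such sheets to be smooth. In space, ellipticity is lost and rough sheets exist. We show that the problem is instead subelliptic, and is governed by two scalars: the jump $a$ of the normal pressure gradient and the twist $\beta$ of the two velocities. The sheet is $\mathrm C^\infty$ in space wherever $(a,\beta)$ avoids the Heisenberg fan. A sheet with non-vanishing twist is $\mathrm C^\infty$ outside a closed nowhere dense set, on which $a/\beta$ is an odd integer. As a consequence, on every smooth closed surface, generic smooth vortex sheet data admit no classical evolution.
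\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The aim of this paper is to find out where a three-dimensional vortex sheet is forced to be smooth. We prove a three-dimensional counterpart of the planar regularity theorems of Lebeau \cite{Lebeau} and Wu \cite{Wu}. It contains a quantization condition which does not appear in those theorems.

Vortex sheets are the basic examples of flows whose vorticity is a singular measure. Chen, Gmeineder and Torres \cite{CGT} proposed the curl-measure fields $\mathscr{CM}^p$ as the framework for such flows and constructed their tangential traces; see also \cite{NolanTorres}. In \cite[\S 8.2]{CGT}, they single out the behaviour of Euler flows along their discontinuities as a basic problem. They write down the jump conditions and the three-dimensional Birkhoff--Rott equation, and leave its solution theory open. We take up this problem in the following class, which also allows for two densities and for gravity.

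\begin{definition}[Classical vortex sheets]\label{def:sheet}
Let $\rho_\pm>0$, $\mathbf g\in\R^3$ and $0<\alpha<1$. Let $\Omega\subset\R^3$ be open, and let $I$ be an open interval or $I=[0,T)$. Let $\Sh=\bigcup_t\{t\}\times\Sigma_t$ divide $I\times\Omega$ into two sides $\Omega^\pm$, and suppose that $\Sh$ is locally, in suitable Cartesian coordinates, the graph $x_3=\eta(t,x_1,x_2)$ of a $\mathrm C^{2,\alpha}$-function. We call $(\Sh,\uu^\pm,p^\pm)$ a \emph{classical vortex sheet} if $\uu^\pm$ are of class $\mathrm C^{1,\alpha}$ up to $\Sh$, if $p^\pm$ and $\nabla p^\pm$ are continuous up to $\Sh$, and if
\begin{align}
&\rho_\pm\big(\partial_t\uu^\pm+(\uu^\pm\cdot\nabla)\uu^\pm\big)+\nabla p^\pm=\rho_\pm\mathbf g,\quad \di\uu^\pm=0,\quad\curl\uu^\pm=0&&\text{in }\Omega^\pm,\label{eq:euler}\\
&D_\pm:=\partial_t+\uu^\pm\cdot\nabla\ \text{ are tangent to }\Sh,\qquad p^+=p^-&&\text{on }\Sh.\label{eq:jump}
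\end{align}
\end{definition}

Let $\nn$ be the unit normal to $\Sigma_t$ pointing into $\Omega^+$, and let $\jj:=\uu^+-\uu^-$. The velocity is locally a $\mathscr{CM}^\infty$-field with vorticity $\nn\times\jj\,\mathscr H^2\llcorner\Sigma_t$. We call the integral curves of $\jj$ the \emph{slip lines}. The vortex lines have the direction $\boldsymbol\ell:=\nn\times\jj/|\jj|$. For $\rho_+=\rho_-$, the system \eqref{eq:euler}--\eqref{eq:jump} is the one from which the Birkhoff--Rott equation is derived.

A point of $\Sh$ is \emph{regular} if all spatial derivatives of $\eta$ and of the traces $\uu^\pm|_{\Sh}$ are bounded near it. Otherwise it is \emph{singular}. Near a regular point, the harmonic fields $\uu^\pm(t,\cdot)$ are smooth up to $\Sigma_t$ by Schauder theory.

\subsection{The Kelvin--Helmholtz problem}
Analytic vortex sheets exist for a short time in two and three dimensions, by Sulem, Sulem, Bardos and Frisch \cite{SSBF}. For their desingularization in three dimensions, see \cite{EFM}. In spaces of finite smoothness the problem is ill-posed; see Ebin \cite{Ebin}, Duchon and Robert \cite{DuchonRobert}, and Caflisch and Orellana \cite{CaflischOrellana}.

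In the plane, the reason is that the equations are elliptic in space and time wherever $\jj\neq0$. Lebeau \cite{Lebeau} deduced that $\mathrm C^{1,\alpha}$-sheets of non-vanishing strength are smooth, and indeed analytic. Wu \cite{Wu} proved analyticity in a class of chord-arc curves, and Kamotski and Lebeau \cite{KamotskiLebeau} treated unequal densities. In space, waves whose crests are parallel to $\jj$ do not feel the shear, and the literal analogue of these theorems is false.

\begin{example}[Rough sheets]\label{ex:rough}
Let $\rho_+=\rho_-$ and $\mathbf g=0$. For any $\eta\in\mathrm C^{2,\alpha}(\R)$, the surface $x_3=\eta(x_2)$ with $\uu^\pm=(\pm1,0,0)$ and $p^\pm=0$ is a classical vortex sheet. For suitable $\eta$, all of its points are singular.
\end{example}

To the best of our knowledge, no substitute for the planar theory has been available. The closest three-dimensional result is due to Alazard and M\'etivier \cite{AM}. It concerns doubly periodic travelling water waves, with a single fluid, under a Diophantine condition.

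\subsection{Main results}
The vector fields $D_\pm$ live on the three-dimensional manifold $\Sh$. Their bracket $\bb:=[D_+,D_-]=D_+\uu^--D_-\uu^+$ is tangent to $\Sigma_t$. We define the \emph{Taylor coefficient} and the \emph{twist} by
\begin{align}\label{eq:invariants}
a:=\nn\cdot(\nabla p^+-\nabla p^-),\qquad \beta:=\sqrt{\rho_+\rho_-}\,|\bb\cdot\boldsymbol\ell|,
\end{align}
with $\beta:=0$ where $\jj=0$. Thus $\beta>0$ exactly where $D_\pm$ span a contact structure. If $\rho_\pm=1$, then \eqref{eq:euler} gives $\bb=a\nn+S\jj$ with the symmetric matrix $S:=\nabla\uu^++\nabla\uu^-$. Hence
\begin{align}\label{eq:equaldensity}
a=-\nn\cdot S\jj,\qquad\beta=|\boldsymbol\ell\cdot S\jj|
\end{align}
can be read off from the velocity at one instant. In Example \ref{ex:rough}, both vanish. The \emph{Heisenberg fan} and the \emph{resonance sets} are
\begin{align*}
\mathfrak F&:=\{(a,0)\colon a\geq0\}\cup\bigcup_{m=0}^\infty\{((2m+1)\beta,\beta)\colon\beta>0\}\subset\R^2,\\
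R_m&:=\{\beta>0,\ a=(2m+1)\beta\}\subset\Sh .
\end{align*}
Our results are the following; see also Table \ref{table}.
\begin{itemize}
\item \textbf{Theorem \ref{thm:main}.} At interior times, every point with $(a,\beta)\notin\mathfrak F$ is regular, and so is every interior point of $R_m$. In the region $\{\beta>0\}$, the singular set is therefore closed and nowhere dense, and $a/\beta$ is an odd integer on it.
\item \textbf{Corollary \ref{cor:dichotomy}.} Without any hypothesis on $a$ or $\beta$, the following holds near each point of a dense open subset of $\{\jj\neq0\}$. Either the sheet is smooth, or its slip lines are material curves for both fluids, as in Example \ref{ex:rough}.
\item \textbf{Theorems \ref{thm:initial} and \ref{thm:generic}.} Where $a<\beta$, a smooth initial sheet can evolve classically only if its strength is smooth. For equal densities and any smooth closed surface, the smooth data which admit a classical evolution form a meagre set.
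\end{itemize}

\begin{table}[t]
\centering
\begin{tabular}{l l l}
\hline\hline
Region & Behaviour & Result\\
\hline
$a<\beta$ & regular & Theorems \ref{thm:main}, \ref{thm:initial}\\
$\beta>0$, $a/\beta\notin\{1,3,5,\dots\}$ & regular & Theorem \ref{thm:main}\\
interior of $R_m$ & regular & Theorem \ref{thm:main}\\
rest of $R_m$; $\beta=0<a$ & rough linearized waves occur & Example \ref{ex:fan}\\
$a=\beta=0$ & rough sheets occur & Example \ref{ex:rough}\\
\hline
\end{tabular}
\vspace{0.2cm}
\caption{Regularity of classical vortex sheets.}\label{table}
\end{table}

\begin{rem}[Scope]
We assume $\mathrm C^{2,\alpha}$-regularity, which is just above what is needed to define $a$ and $\beta$; general $\mathscr{CM}^p$-solutions are not treated. We obtain smoothness and not analyticity, which can fail off the fan already for the linearized equations. Example \ref{ex:fan} shows that no point of $\mathfrak F$ can be omitted for the linearized equations. We construct singular solutions of the nonlinear equations only at the vertex $a=\beta=0$.
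\end{rem}

\subsection{Interplay with subelliptic operators}
At high frequencies, a normal displacement $h$ of the sheet satisfies
\begin{align}\label{eq:heuristic}
\rho_+D_+^2h+\rho_-D_-^2h+a\,(-\Delta_{\Sigma_t})^{1/2}h\approx0 .
\end{align}
For wave vectors $k\boldsymbol\ell$, the negative of the sum of squares is a harmonic oscillator with eigenvalues $(2m+1)\beta k$. These have the same order as the last term in \eqref{eq:heuristic}.

In linear theory, this mechanism is classical; see Grushin \cite{Grushin}, Folland and Stein \cite{FollandStein}, and H\"ormander \cite{Hormander75}, whose method of localizing in phase space we follow. The name of $\mathfrak F$ is taken from Strichartz \cite{Strichartz}. Nonlinear hypoellipticity by paradifferential calculus goes back to Bony \cite{Bony} and Xu \cite{Xu}. We use the slope and the velocity traces as unknowns, as Alazard, Burq and Zuily \cite{ABZ} do for water waves.

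Our contribution is to identify this structure in the Euler equations and to justify \eqref{eq:heuristic} locally at $\mathrm C^{2,\alpha}$-regularity. We also observe a nonlinear effect. If resonance persists on an open set, it provides a second equation for $h$, and this equation eliminates the resonant mode.

\subsection{Organization of the paper}
In \S\ref{sec:prelim}, we write the equations on the sheet and introduce wave packets. The model operator is studied in \S\ref{sec:model}, and the Euler equations are reduced to it in \S\ref{sec:reduction}. The regularity theorem is proved in \S\ref{sec:main}, and the Cauchy problem is treated in \S\ref{sec:cauchy}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}\ 

\textbf{Coordinates.} We write the sheet as $x_3=\eta(q)$, where $q=(t,x)\in\R\times\R^2$. We put
\[
\zeta:=\nabla_x\eta,\quad \NN:=(-\zeta,1),\quad\nn=\NN/|\NN|,\quad \boldsymbol\tau_1:=(1,0,\zeta_1),\quad\boldsymbol\tau_2:=(0,1,\zeta_2).
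\]
Vectors in $\R^2$ are identified with horizontal vectors in $\R^3$.

\textbf{Traces.} For $\pm y\geq0$, let $\widetilde\uu^\pm(q,y):=\uu^\pm(q,\eta(q)+y)$. The traces are $\ww^\pm:=\widetilde\uu^\pm(\cdot,0)$, with horizontal parts $V^\pm$. In these coordinates, $D_\pm=\partial_t+V^\pm\cdot\nabla_x$.

\textbf{Spaces and constants.} We put $\HH^\sigma:=\mathrm L^2_t\mathrm H^\sigma_x$, and $\|\cdot\|$ is the $\mathrm L^2$-norm in $q$. Constants in $\lesssim$ never depend on frequencies or wave packets.

\subsection{The equations on the sheet}
The tangency in \eqref{eq:jump} means that $D_\pm\eta=w_3^\pm$. Applying $D_+-D_-$ and $[D_+,D_-]$ to $\eta$ shows that $\NN\cdot\jj=\NN\cdot\bb=0$. Differentiating in $x$ gives
\begin{align}\label{eq:K}
D_\pm\zeta_i=\NN\cdot\partial_i\ww^\pm,\qquad\partial_1\zeta_2=\partial_2\zeta_1 .
\end{align}
The tangential derivatives of $p^\pm$ agree on $\Sigma_t$. Hence \eqref{eq:euler} yields
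\begin{align}\label{eq:D}
\GG:=\rho_+D_+\ww^+-\rho_-D_-\ww^--(\rho_+-\rho_-)\mathbf g=-a\nn,\qquad\text{so that }\ \boldsymbol\tau_i\cdot\GG=0 .
\end{align}
Finally, the chain rule gives
\begin{align}\label{eq:I}
(\nabla_x+\NN\partial_y)\cdot\widetilde\uu^\pm=0,\qquad(\nabla_x+\NN\partial_y)\times\widetilde\uu^\pm=0 .
\end{align}

\subsection{Paraproducts}
Let $\Delta_l$ and $S_l$ be the usual Littlewood--Paley operators in $x$, and let $T_cf:=\sum_{l\geq3}S_{l-3}c\,\Delta_lf$. The following facts are standard; see \cite{Bony}, \cite[\S 2.8]{BCD} and \cite[Chapters 5--6]{Metivier}.

\begin{lem}\label{lem:bony}
Let $\sigma\in\R$. For functions on $\R^2$, the following hold:
\begin{enumerate}
\item $\|T_cf\|_{\mathrm H^\sigma}\lesssim\|c\|_{\mathrm L^\infty}\|f\|_{\mathrm H^\sigma}$.
\item If $\sigma>0$, then $\|cf-T_cf\|_{\mathrm H^\sigma}\lesssim\|c\|_{\mathrm H^\sigma}\|f\|_{\mathrm L^\infty}$ and
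\[
\|cf-T_cf-T_fc\|_{\mathrm H^{\sigma+\alpha}}\lesssim\|c\|_{\mathrm H^\sigma}\|f\|_{\mathrm C^{0,\alpha}}.
\]
\item $\|[T_c,T_d]f\|_{\mathrm H^{\sigma+1}}\lesssim\|c\|_{\mathrm W^{1,\infty}}\|d\|_{\mathrm W^{1,\infty}}\|f\|_{\mathrm H^\sigma}$.
\item If $\sigma>0$ and $F$ is smooth with $F(0)=0$, then, for vector-valued $f$,
\[
\|F(f)-T_{F'(f)}f\|_{\mathrm H^{\sigma+\alpha}}\leq C(\|f\|_{\mathrm C^{0,\alpha}})\|f\|_{\mathrm H^\sigma}.
\]
\end{enumerate}
\end{lem}
Each bound is linear in one Sobolev norm, so it can be squared and integrated in the parameters $t$ and $y$.

\subsection{Wave packets}
Fix $\varepsilon:=\alpha/10$. We choose points $\xi_\kappa\in\R^2$ with $\lambda=\lambda_\kappa:=|\xi_\kappa|\geq1$, of which $\lesssim\lambda^{4\varepsilon}$ lie in each dyadic shell. We also choose real functions $\varphi_\kappa$, supported in the ball of radius $\frac12\lambda^{1-2\varepsilon}$ around $\xi_\kappa$, such that
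\[
|\partial^\gamma\varphi_\kappa|\lesssim_\gamma\lambda^{-(1-2\varepsilon)|\gamma|},\qquad\sum_\kappa\varphi_\kappa^2\leq1\quad\text{with equality for }|\xi|\geq2 .
\]
Let $P_\kappa$ be the Fourier multiplier in $x$ with symbol $\varphi_\kappa$. For each $\kappa$, let $\sum_Q\chi_Q^2=1$ be a smooth partition of unity in $q$. Here $\chi_Q$ is supported in a cube $Q$ of side $\lambda^{-1/2+\varepsilon}$, the cubes have bounded overlap, and $|\nabla_q\chi_Q|\lesssim\lambda^{1/2-\varepsilon}$.

For $\nu=(\kappa,Q)$, we fix $q_\nu\in Q$ and define the \emph{wave packet}
\[
Wf=W_\nu f:=\chi_QP_\kappa f .
\]
We write $\xi=\xi_\kappa$ and $c_\nu:=c(q_\nu)$. Given a bounded open set $U$, we only consider indices with $q_\nu\in U$. For a family $(f_\nu)$, we write
\[
f_\nu=\OO_\sigma\qquad\text{if}\qquad [f]_\sigma^2:=\sum_\nu\lambda^{2\sigma}\|f_\nu\|^2<\infty .
\]
Multiplication by $\lambda^r$ turns $\OO_\sigma$ into $\OO_{\sigma-r}$.

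\begin{lem}[Freezing of coefficients]\label{lem:freeze}
Let $f\in\HH^\sigma$. Then $Wf=\OO_\sigma$, and the following hold, with bounds linear in the norms involved:
\begin{enumerate}
\item If $f\in\HH^0$ vanishes near $\overline U$, then $Wf=\OO_{\sigma'}$ for all $\sigma'$. If $Wf=\OO_{\sigma+\varepsilon}$, then $f\in\HH^{\sigma+\varepsilon}$ locally in $U$.
\item If $c\in\mathrm C^{0,\alpha}(\R^3)$, then $WT_cf=c_\nu Wf+\OO_{\sigma+\varepsilon}$.
\item Both $W\nabla_xf$ and $\nabla_xWf$ equal $i\xi Wf+\OO_{\sigma-1+\varepsilon}$.
\item If $V\in\mathrm C^{1,\alpha}(\R^3;\R^2)$ and $D=\partial_t+V\cdot\nabla_x$, then
\begin{align*}
&W(\partial_t+T_V\cdot\nabla_x)f=D^\nu Wf+\OO_{\sigma-1/2+\varepsilon},\\
&\text{where}\quad D^\nu:=\partial_t+V_\nu\cdot\nabla_x+i\,\xi\cdot(\nabla_qV)_\nu(q-q_\nu).
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion is Plancherel's theorem. The kernel of $P_\kappa$ is bounded by $C_Mr^{-2}(1+|x|/r)^{-M}$ for all $M$, where $r=\lambda^{-1+2\varepsilon}$. This gives the first part of (a). For $c\in\mathrm C^{0,\theta}$ with $0<\theta\leq1$, it also gives $\|[P_\kappa,c]\|_{\mathrm L^2\to\mathrm L^2}\lesssim r^\theta$.

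Only the terms with $2^l\sim\lambda$ contribute to $P_\kappa T_cf$, and for these $|S_{l-3}c-c|\lesssim\lambda^{-\theta}$. So, for large $\lambda$,
\[
\|P_\kappa T_cf-cP_\kappa f\|\lesssim\lambda^{-\theta+2\varepsilon}\sum_{2^l\sim\lambda}\|\Delta_lf\| .
\]
Counting the points $\xi_\kappa$ in each shell, we obtain
\begin{align}\label{eq:comm}
\sum_\kappa\lambda^{2(\sigma+\theta-4\varepsilon)}\|P_\kappa T_cf-cP_\kappa f\|^2\lesssim\|f\|_{\HH^\sigma}^2 .
\end{align}

For the second part of (a), let $\psi\in\mathrm C_c^\infty(U)$. Then $\psi-T_\psi$ is smoothing, and $\|\psi P_\kappa f\|^2\lesssim\sum_{q_\nu\in U}\|W_\nu f\|^2$ for large $\lambda$. It remains to use \eqref{eq:comm} with $c=\psi$ and $\theta=1$.

Assertion (b) follows from \eqref{eq:comm}, since $\alpha-4\varepsilon\geq\varepsilon$ and $|c-c_\nu|\lesssim\lambda^{-\alpha(1/2-\varepsilon)}\leq\lambda^{-\varepsilon}$ on $Q$. Assertion (c) follows from
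\begin{align}\label{eq:twobounds}
\|(\nabla_x-i\xi)P_\kappa f\|\leq\lambda^{1-2\varepsilon}\|P_\kappa f\|,\qquad\sum_Q|\nabla_q\chi_Q|^2\lesssim\lambda^{1-2\varepsilon}.
\end{align}

For (d), estimate \eqref{eq:comm} with $\theta=1$ replaces $WT_V\cdot\nabla_xf$ by $\chi_QV\cdot\nabla_xP_\kappa f$, up to $\OO_{\sigma-4\varepsilon}$. Next we replace $V$ by its affine Taylor polynomial at $q_\nu$. The error on $Q$ is $\lesssim\lambda^{-(1+\alpha)(1/2-\varepsilon)}\leq\lambda^{-1/2-\varepsilon}$. In the linear term of this polynomial, we replace $\nabla_x$ by $i\xi$. By \eqref{eq:twobounds}, this costs a factor $\lambda^{-1/2+\varepsilon}\lambda^{1-2\varepsilon}=\lambda^{1/2-\varepsilon}$. Commuting $\chi_Q$ with $\partial_t+V_\nu\cdot\nabla_x$ costs the same factor. All four errors are $\OO_{\sigma-1/2+\varepsilon}$.
\end{proof}

\section{The Model Operator}\label{sec:model}
In this section, $X$ and $Y$ are operators on $\R^3$ of the form $v\cdot\nabla+iL$, where $v\in\R^3$ and $L$ is a real affine function. They are skew-symmetric, and $[X,Y]=i\mu$ for some $\mu\in\R$.

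\begin{lem}[Oscillator estimates]\label{lem:model}
Let $0<\delta<1$ and $a\in\R$ with $|a|,|\mu|\leq1/\delta$. Let $h\in\mathrm H^1(\R^3)$ have compact support and satisfy
\begin{align}\label{eq:model}
(X^2+Y^2+a)h=f_0+Xf_1+Yf_2
\end{align}
with $f_i\in\mathrm L^2$. Let $\Phi$ be the sum of the norms of all $f_i$ that occur. Then
\begin{align}\label{eq:energy}
\|Xh\|+\|Yh\|\leq C(\delta)(\|h\|+\Phi).
\end{align}
Moreover, $\|h\|\leq C\Phi$ in each of the following cases, with $C$ depending only on $\delta$ and, in {\rm(c)}, on $m_0$:
\begin{enumerate}
\item $a\leq|\mu|-\delta$.
\item $|\mu|\geq\delta$, and $\big|a-(2m+1)|\mu|\big|\geq\delta$ for all integers $m\geq0$.
\item The inequalities of {\rm(b)} hold for all $m\neq m_0$, and in addition
\begin{align}\label{eq:second}
\big(X^2-Y^2+iM(XY+YX)+\gamma\big)h=f_3+Xf_4+Yf_5
\end{align}
for some $M\in\R$ and $\gamma\in\mathbb C$ with $M\mu\geq0$ and $|M|,|\gamma|\leq1/\delta$.
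\end{enumerate}
If $h$ vanishes outside a half-space, then \eqref{eq:energy} and {\rm(a)} only require \eqref{eq:model} in the open half-space.
\end{lem}

\begin{proof}
Put $E^2:=\|Xh\|^2+\|Yh\|^2$. Testing \eqref{eq:model} with $h$, which is also admissible in the half-space case, gives
\[
E^2-a\|h\|^2\leq\Phi\,(\|h\|+E).
\]
This implies \eqref{eq:energy}. The commutation relation gives $|\mu|\|h\|^2\leq2\|Xh\|\|Yh\|\leq E^2$. In case (a), the left-hand side above is thus at least $\delta\|h\|^2$, and the claim follows from \eqref{eq:energy}.

Now let $|\mu|\geq\delta$. Affine symplectic maps are implemented by unitary operators which preserve the Schwartz space \cite[Theorem 18.5.9]{Hormander3}. We may therefore assume that
\[
X=|\mu|^{1/2}\partial_r,\qquad Y=i\sgn(\mu)|\mu|^{1/2}r,
\]
where $r$ is the first coordinate. Let $h_m,f_{i,m}\in\mathrm L^2(\R^2)$ be the coefficients with respect to the Hermite functions $H_m(r)$. The operators $A=(r+\partial_r)/\sqrt2$ and $A^*=(r-\partial_r)/\sqrt2$ satisfy $AH_m=\sqrt mH_{m-1}$ and $A^*H_m=\sqrt{m+1}H_{m+1}$. Hence \eqref{eq:model} yields
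\[
\big|a-(2m+1)|\mu|\big|\,\|h_m\|\lesssim\sqrt{m+1}\sum_{i=0}^2\sum_{|m'-m|\leq1}\|f_{i,m'}\| .
\]
Whenever the first factor is at least $\delta$, it is at least $c(\delta)(m+1)$. This proves (b). In case (c), it gives $\sum_{m\neq m_0}\|h_m\|^2\lesssim\Phi^2$.

It remains to bound $h_{m_0}$. Since $M\mu\geq0$, we have
\begin{align*}
X^2-Y^2+iM(XY+YX)&=|\mu|\big(\partial_r^2+r^2-|M|(r\partial_r+\partial_rr)\big)\\
&=|\mu|\big((1+|M|)(A^*)^2+(1-|M|)A^2\big).
\end{align*}
The coefficient of $H_{m_0+2}$ in \eqref{eq:second} therefore bounds $\|h_{m_0}\|$ by a multiple of $\|h_{m_0+2}\|+\|h_{m_0+4}\|+\Phi$. This proves (c).
\end{proof}

\section{Reduction of the Euler Equations to the Model Operator}\label{sec:reduction}

\subsection{Setting}
Let $s>0$. We say that $(\mathrm H_s)$ holds at $q_0$ if, for some $y_0>0$ and some smooth cut-off $\chi$ equal to $1$ near $q_0$,
\[
\chi\zeta\in\HH^s,\qquad\chi\ww^\pm\in\HH^{s+1/2},\qquad\nabla_{x,y}(\chi\widetilde\uu^\pm)\in\mathrm L^2(\{0<\pm y<y_0\};\HH^s).
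\]
By Definition \ref{def:sheet}, $(\mathrm H_{\alpha/2})$ holds at every point.

Assume $(\mathrm H_s)$ at $q_0$. We replace $\zeta,\ww^\pm,\widetilde\uu^\pm$ by their products with $\chi$, without changing notation. Let $U$ be a neighbourhood of $q_0$ with $\chi=1$ near $\overline U$. Equations \eqref{eq:K}--\eqref{eq:I} still hold near $\overline U$. By Lemma \ref{lem:freeze}(a), their failure elsewhere produces errors $\OO_\sigma$ for all $\sigma$, which we suppress.

In formulas for wave packets, $\nn,\NN,\jj,\bb,\boldsymbol\ell$ and $a$ are evaluated at $q_\nu$. We write the tangential part of $\xi$ as
\[
\xi-(\xi\cdot\nn)\nn=k\ee,\qquad|\ee|=1,\qquad\lambda/|\NN|\leq k\leq\lambda .
\]
The packet of the normal displacement and the normalized derivatives are
\begin{align}\label{eq:defh}
h:=\frac{\xi\cdot W\zeta}{i|\NN||\xi|^2}=\OO_{s+1},\qquad X:=\sqrt{\rho_+/k}\,D_+^\nu,\qquad Y:=\sqrt{\rho_-/k}\,D_-^\nu .
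\end{align}
Each $h$ is of class $\mathrm C^1$ with compact support. From the definition of $D_\pm^\nu$, we compute
\[
[D_+^\nu,D_-^\nu]=i\,\xi\cdot(D_+V^--D_-V^+)_\nu=i\,\xi\cdot\bb .
\]
Since $\bb$ is tangential, this means that
\begin{align}\label{eq:mu}
[X,Y]=i\mu,\qquad\mu:=\sqrt{\rho_+\rho_-}\;\ee\cdot\bb .
\end{align}

\subsection{The reduction}
\begin{prop}\label{prop:reduction}
In this setting, the following hold:
\begin{enumerate}
\item $W\zeta=i|\NN|h\,\xi+\OO_{s+\varepsilon}$ and $W\ww^\pm=(D_\pm^\nu h)(\nn\mp i\ee)+\OO_{s+1/2+\varepsilon}$.
\item Equation \eqref{eq:model} holds with $f_0,f_1,f_2=\OO_{s+1+\varepsilon}$.
\item Suppose that $q_0$ is an interior point of $R_{m_0}$ and that $U$ is small. Orient $\boldsymbol\ell$ so that $\boldsymbol\ell\cdot\bb>0$. Then \eqref{eq:second} holds with $M=(2m_0+1)\,\boldsymbol\ell\cdot\ee$, with uniformly bounded $\gamma$, and with $f_3,f_4,f_5=\OO_{s+1+\varepsilon}$.
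\end{enumerate}
\end{prop}

\begin{proof}
Put $\mathcal D_\pm:=\partial_t+T_{V^\pm}\cdot\nabla_x$. By Lemma \ref{lem:bony}(b),
\begin{align}\label{eq:paraD}
D_\pm f-\mathcal D_\pm f\in\HH^{s+1/2}\qquad\text{for every Lipschitz function }f .
\end{align}

\emph{Step 1. The kinematic condition.} The second equation in \eqref{eq:K} and Lemma \ref{lem:freeze}(c) give $\xi_1W\zeta_2-\xi_2W\zeta_1=\OO_{s-1+\varepsilon}$. This is the first formula in (a). In the first equation of \eqref{eq:K}, we use \eqref{eq:paraD} and $(\zeta-T_\zeta)\cdot\partial_iV^\pm\in\HH^s$. Lemma \ref{lem:freeze}(b)--(d) then give
\[
D_\pm^\nu W\zeta=i\xi\,(\NN\cdot W\ww^\pm)+\OO_{s-1/2+\varepsilon}.
\]
Taking the scalar product with $\xi$, we obtain
\begin{align}\label{eq:normal}
\nn\cdot W\ww^\pm=D_\pm^\nu h+\OO_{s+1/2+\varepsilon}.
\end{align}

\emph{Step 2. The equations in the bulk.} Let $\vv(y):=W\widetilde\uu^+(\cdot,y)$ for $0\leq y\leq y_0$. In \eqref{eq:I}, we split $\zeta=T_\zeta+(\zeta-T_\zeta)$. By Lemma \ref{lem:freeze}(b), (c) and Lemma \ref{lem:bony}(b),
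\[
(i\xi+\NN\partial_y)\cdot\vv=F,\qquad(i\xi+\NN\partial_y)\times\vv=F .
\]
Here and below, $F$ denotes any family $F'+F''$ with
\begin{align}\label{eq:F}
\int_0^{y_0}[F'(y)]_{s+\varepsilon}^2\,\mathrm dy<\infty,\qquad\sup_y\,[F''(y)]_s<\infty .
\end{align}
The part $F''$ comes from $(\zeta-T_\zeta)\partial_y\widetilde\uu^+$, where $\partial_y\widetilde\uu^+$ is bounded.

We have $i\xi+\NN\partial_y=ik\ee+\nn\partial$ with $\partial:=|\NN|\partial_y+i\xi\cdot\nn$. Let $v_1,v_2,v_3$ be the components of $\vv$ in the frame $(\ee,\nn\times\ee,\nn)$. The system becomes
\[
ikv_1+\partial v_3=F,\qquad\partial v_1-ikv_3=F,\qquad\partial v_2=F,\qquad kv_2=F,
\]
and therefore
\begin{align}\label{eq:ODE}
(\partial-k)(v_1+iv_3)=F,\qquad(\partial-k)v_2=F,\qquad(\partial+k)(v_1-iv_3)=F .
\end{align}
Let $Z$ be $v_1+iv_3$ or $v_2$. Integrating backwards from $y_0$, we find $c>0$ such that
\[
\|Z(0)\|\lesssim e^{-c\lambda y_0}\|Z(y_0)\|+\int_0^{y_0}e^{-c\lambda y}\|F(y)\|\,\mathrm dy .
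\]
The first term is $\OO_\sigma$ for all $\sigma$. By the Cauchy--Schwarz inequality, $F'$ contributes $\OO_{s+1/2+\varepsilon}$. By Minkowski's inequality and $\lambda^{3/4}e^{-c\lambda y}\lesssim y^{-3/4}$, the part $F''$ contributes $\OO_{s+3/4}$. Hence
\[
W\ww^+=(\nn\cdot W\ww^+)(\nn-i\ee)+\OO_{s+1/2+\varepsilon}.
\]
On the side $y<0$, the quantities $v_1+iv_3$ and $v_1-iv_3$ exchange their roles. Together with \eqref{eq:normal}, this proves (a).

\emph{Step 3. A linearization formula.} Let $c$ be a smooth function of $(\zeta,\ww^+,\ww^-)$. Let $v$ be a component of $\ww^+$ or $\ww^-$, and let $D\in\{D_+,D_-\}$, with corresponding $V$ and $\mathcal D$. We claim that
\begin{align}
Wc&=(\partial_\zeta c)_\nu\cdot W\zeta+\OO_{s+\varepsilon},\label{eq:lin1}\\
W(c\,Dv)&=D^\nu\big(c_\nu Wv+\OO_{s+1/2+\varepsilon}\big)+(Dv)_\nu\,(\partial_\zeta c)_\nu\cdot W\zeta+\OO_{s+\varepsilon}.\label{eq:lin2}
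\end{align}
For constant $c$, this follows from \eqref{eq:paraD} and Lemma \ref{lem:freeze}(d). So let $c(0)=0$. By Lemma \ref{lem:bony}(d), we have $c\in\HH^s$. The same lemma and Lemma \ref{lem:freeze}(b) give \eqref{eq:lin1}, because $\ww^\pm\in\HH^{s+1/2}$.

Since $Dv\in\mathrm C^{0,\alpha}$, Lemma \ref{lem:bony}(b) and \eqref{eq:paraD} show that
\[
c\,Dv-T_c\mathcal Dv-T_{Dv}c\in\HH^{s+\varepsilon}.
\]
The functions $c$ and $V$ are Lipschitz in $q$. So, by Lemma \ref{lem:bony}(a) and (c),
\[
T_c\mathcal Dv-\mathcal DT_cv=-T_{\partial_tc}v-T_V\cdot T_{\nabla_xc}v+[T_c,T_V]\cdot\nabla_xv\in\HH^{s+1/2}.
\]
We apply Lemma \ref{lem:freeze}(d) to $\mathcal DT_cv$, and Lemma \ref{lem:freeze}(b) to $T_cv$ and $T_{Dv}c$. With \eqref{eq:lin1}, this yields \eqref{eq:lin2}.

\emph{Step 4. The pressure condition.} We write $\equiv$ for equality up to
\[
\OO_{s+\varepsilon}+D_+^\nu\OO_{s+1/2+\varepsilon}+D_-^\nu\OO_{s+1/2+\varepsilon}.
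\]
After division by $k$, such an error has the form $f_0+Xf_1+Yf_2$ with $f_i=\OO_{s+1+\varepsilon}$. We apply Step 3 to $\boldsymbol\tau_i\cdot\GG=0$. The third component of $\GG$ is $-a/|\NN|$, so
\[
\rho_+D_+^\nu(\boldsymbol\tau_{i,\nu}\cdot W\ww^+)-\rho_-D_-^\nu(\boldsymbol\tau_{i,\nu}\cdot W\ww^-)-\frac a{|\NN|}W\zeta_i\equiv0 .
\]
Write $\ee=e_1\boldsymbol\tau_{1,\nu}+e_2\boldsymbol\tau_{2,\nu}$, and note that $e_1\xi_1+e_2\xi_2=k$. We multiply by $e_i$, sum over $i$ and insert (a). This gives
\[
-i\big(\rho_+(D_+^\nu)^2+\rho_-(D_-^\nu)^2+ak\big)h\equiv0,
\]
which proves (b).

\emph{Step 5. The resonance condition.} In the situation of (c), the identity
\[
\nn\cdot\GG+(2m_0+1)\sqrt{\rho_+\rho_-}\;\boldsymbol\ell\cdot(D_+\ww^--D_-\ww^+)=0
\]
holds near $\overline U$. There $\jj\neq0$, so $\nn$ and $\boldsymbol\ell=\pm\nn\times\jj/|\nn\times\jj|$ are smooth functions of $(\zeta,\ww^+,\ww^-)$, and Step 3 applies. By (a), the terms containing $W\zeta$ add up to $\gamma kh+\OO_{s+\varepsilon}$ with bounded $\gamma$. For the other terms, we use \eqref{eq:normal} and $\boldsymbol\ell\cdot W\ww^\pm=\mp i(\boldsymbol\ell\cdot\ee)D_\pm^\nu h+\OO_{s+1/2+\varepsilon}$. The result is
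\[
\big(\rho_+(D_+^\nu)^2-\rho_-(D_-^\nu)^2+iM\sqrt{\rho_+\rho_-}\,(D_+^\nu D_-^\nu+D_-^\nu D_+^\nu)+\gamma k\big)h\equiv0 .
\]
Division by $k$ gives (c).
\end{proof}

\section{The Regularity Theorem for Vortex Sheets}\label{sec:main}

\subsection{The regularity theorem}
\begin{theorem}[Regularity of Three-Dimensional Vortex Sheets]\label{thm:main}
Let $(\Sh,\uu^\pm,p^\pm)$ be a classical vortex sheet on an open time interval. A point $q_0\in\Sh$ is regular in each of the following cases:
\begin{enumerate}
\item $a<\beta$ at $q_0$.
\item $\beta>0$ and $a/\beta\notin\{1,3,5,\dots\}$ at $q_0$.
\item $q_0$ is an interior point of $R_{m_0}$, relative to $\Sh$, for some $m_0\geq0$.
\end{enumerate}
In particular, the singular set is contained in
\[
\{\beta=0,\ a\geq0\}\cup\bigcup_{m=0}^\infty(R_m\setminus\operatorname{int}R_m),
\]
and its intersection with $\{\beta>0\}$ is relatively closed and nowhere dense.
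\end{theorem}

\begin{proof}
The function $a$ is continuous, and $\beta$ is continuous on $\{\jj\neq0\}$. Hence the points satisfying one of (a)--(c) form an open set $\mathcal G$. Let $q_0\in\mathcal G$. In Steps 1--3, we show that $(\mathrm H_s)$ at $q_0$ implies $(\mathrm H_{s+\varepsilon})$ at $q_0$. We use the setting of \S\ref{sec:reduction}.

\emph{Step 1. The gain for the displacement.} We claim that, for small $U$,
\begin{align}\label{eq:gain}
h=\OO_{s+1+\varepsilon}.
\end{align}
If $a(q_0)<0$, then Lemma \ref{lem:model}(a) applies to every packet with one and the same $\delta$. So \eqref{eq:gain} follows from Proposition \ref{prop:reduction}(b).

Otherwise $\beta(q_0)>0$, and thus $\jj(q_0)\neq0$. We fix a small $\delta_0>0$ and split the packets into two classes.

Suppose first that $|\jj\cdot\ee|\geq\delta_0$. We have $D_\pm^\nu h=\OO_{s+1/2}$ by \eqref{eq:normal}, and $\nabla_xh=i\xi h+\OO_{s+\varepsilon}$ by Lemma \ref{lem:freeze}(c). On the support of $h$, the zero-order terms of $D_\pm^\nu$ are $\lesssim\lambda^{1/2+\varepsilon}$. Since $\jj\cdot\xi=k\,\jj\cdot\ee$, we obtain
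\[
ik(\jj\cdot\ee)h=(D_+^\nu-D_-^\nu)h+\OO_{s+\varepsilon}=\OO_{s+\varepsilon}.
\]
This is \eqref{eq:gain} for the first class.

Suppose next that $|\jj\cdot\ee|<\delta_0$. If $\delta_0$ and $U$ are small, then $\ee$ is as close as we wish to $\pm\boldsymbol\ell(q_0)$. By \eqref{eq:invariants} and \eqref{eq:mu}, the pair $(a,|\mu|)$ of the packet is then as close as we wish to $(a(q_0),\beta(q_0))$. In case (c), moreover, $M\mu>0$ because $\boldsymbol\ell\cdot\bb>0$. By Proposition \ref{prop:reduction}(b) and (c), the corresponding case of Lemma \ref{lem:model} applies with uniform constants. This gives \eqref{eq:gain} for the second class.

\emph{Step 2. The gain for the traces.} By \eqref{eq:energy} and \eqref{eq:gain}, we have $Xh,Yh=\OO_{s+1+\varepsilon}$, that is, $D_\pm^\nu h=\OO_{s+1/2+\varepsilon}$. Proposition \ref{prop:reduction}(a) and Lemma \ref{lem:freeze}(a) now show that
\[
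\zeta\in\HH^{s+\varepsilon},\qquad\ww^\pm\in\HH^{s+1/2+\varepsilon}\qquad\text{locally in }U .
\]

\emph{Step 3. The gain in the bulk.} We repeat Step 2 of Proposition \ref{prop:reduction} with a smaller cut-off. Since now $\zeta\in\HH^{s+\varepsilon}$, the second bound in \eqref{eq:F} holds with $s+\varepsilon$ in place of $s$. We integrate the first two equations in \eqref{eq:ODE} from $y_0$ and the third from $0$. Young's inequality gives
\begin{align*}
\int_0^{y_0/2}\big(\lambda^2\|\vv\|^2+\|\partial_y\vv\|^2\big)\,\mathrm dy\lesssim\int_0^{y_0}\|F\|^2\,\mathrm dy+\lambda\|\vv(0)\|^2+\lambda^2e^{-c\lambda y_0}\|\vv(y_0)\|^2 .
\end{align*}
The right-hand side is summable with the weight $\lambda^{2(s+\varepsilon)}$. The side $y<0$ is analogous. Lemma \ref{lem:freeze}(a), integrated in $y$, yields $(\mathrm H_{s+\varepsilon})$ at $q_0$.

\emph{Step 4. Conclusion.} The gain $\varepsilon$ does not depend on $s$. Starting from $(\mathrm H_{\alpha/2})$, we find that $\zeta$ and $\ww^\pm$ belong to $\HH^\sigma$ locally in $\mathcal G$ for all $\sigma$. Let $f$ be one of them, multiplied by a cut-off supported in $\mathcal G$. Then $f$ is Lipschitz in $t$ with values in $\mathrm L^2_x$. Averaging over a time interval of length $\tau$ gives
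\[
\sup_t\|\Delta_lf(t)\|_{\mathrm L^2_x}\lesssim_\sigma\tau+\tau^{-1/2}2^{-l\sigma}.
\]
The choice $\tau=2^{-l\sigma}$ shows that all $x$-derivatives of $f$ are bounded. Hence every point of $\mathcal G$ is regular.

Finally, the sets $R_m$ are relatively closed in the open set $\{\beta>0\}$ and form a locally finite family there. So the union of the sets $R_m\setminus\operatorname{int}R_m$ is nowhere dense. The singular set is closed by definition.
\end{proof}

\begin{corollary}[Dichotomy]\label{cor:dichotomy}
Every point of a dense open subset of $\{\jj\neq0\}$ has a neighbourhood in $\Sh$ on which one of the following holds:
\begin{enumerate}
\item All points are regular.
\item $\Sh$ is foliated by surfaces tangent to both $D_+$ and $D_-$. In this case, both fluids carry slip lines to slip lines.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, the regular points of $\{\beta>0\}$ and the interior points of $\{\jj\neq0,\,\beta=0\}$ together form a dense open subset of $\{\jj\neq0\}$. Near a point of the second kind, $[D_+,D_-]=\bb$ is parallel to $\jj=D_+-D_-$. The Frobenius theorem for $\mathrm C^1$-distributions gives the foliation. The time slices of its leaves are the slip lines.
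\end{proof}

\subsection{Examples}
We now show that each point of the fan obstructs regularity for the linearized equations. Equation \eqref{eq:weber} below has the form known from accelerating stratified shear flows; see Thorpe \cite{Thorpe}. Here it is produced by strain alone.

\begin{example}[Planar sheets in a strain field]\label{ex:fan}
Let $\rho_\pm=1$, $\mathbf g=0$, $a_0\in\R$ and $\beta_0\geq0$. Let $(\ee_1,\ee_2,\ee_3)(t)$ be an orthonormal frame with $\ee_1'=B\ee_1$, $\ee_2'=-B\ee_2$ and $\ee_3'=-B\ee_3$, where
\[
B:=-\tfrac{\beta_0}2(\ee_1\otimes\ee_2+\ee_2\otimes\ee_1)-\tfrac{a_0}2(\ee_1\otimes\ee_3+\ee_3\otimes\ee_1).
\]
For $\mathbf x\in\R^3$, put $y:=\ee_2\cdot\mathbf x$, $z:=\ee_3\cdot\mathbf x$ and $\jj:=\ee_1+\beta_0t\,\ee_2$. Then $\jj'+B\jj=-a_0\ee_3$. Hence
\[
\uu^\pm=B\mathbf x\pm\tfrac12\jj,\qquad p^\pm=-\tfrac12\mathbf x\cdot(B'+B^2)\mathbf x\pm\tfrac12a_0z
\]
define a classical vortex sheet on $\{z=0\}$, with $D_\pm z=0$ and $D_\pm y=\pm\beta_0t/2$. By \eqref{eq:equaldensity}, we have $(a,\beta)=(a_0,\beta_0)$ at $t=0$.

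We displace the sheet to $z=h(t,y)$ and perturb the velocity potentials by harmonic functions $\psi^\pm(t,y,z)$. The linearization of \eqref{eq:jump} is
\[
\partial_z\psi^\pm=D_\pm h,\qquad D_+\psi^+-D_-\psi^-=a_0h\qquad\text{on }\{z=0\}.
\]
Take $h=h_\lambda(t)e^{i\lambda y}$ with $\lambda>0$, and $\psi^\pm=\mp\lambda^{-1}e^{\mp\lambda z}D_\pm h$. The system reduces to
\begin{align}\label{eq:weber}
2h_\lambda''-\tfrac12\beta_0^2\lambda^2t^2h_\lambda+a_0\lambda h_\lambda=0 .
\end{align}
For $(a_0,\beta_0)\in\mathfrak F$, it has solutions whose size is independent of $\lambda$:
\begin{align*}
h_\lambda(t)&=H_m\big(\sqrt{\beta_0\lambda/2}\;t\big)&&\text{if }a_0=(2m+1)\beta_0>0,\\
h_\lambda(t)&=\cos\big(\sqrt{a_0\lambda/2}\;t\big)&&\text{if }\beta_0=0\leq a_0 .
\end{align*}
The lacunary sums $\sum_{\lambda=2^l}\lambda^{-K}h_\lambda(t)\cos(\lambda y)$ solve the linearized equations. They have arbitrarily high finite regularity for large $K$, but are singular at every point of $\{t=0\}$.

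If $\beta_0=0>a_0$, we may take $h_\lambda=\exp(-\sqrt{|a_0|\lambda/2}\,(t+1))$. For $t>-1$, the sum is then smooth but not analytic in $y$.
\end{example}

\begin{rem}[Regularity in time]
A local theorem cannot improve the regularity in $t$. For $\rho_+=\rho_-$, translating a solution along an arbitrary $\mathrm C^{2,\alpha}$-path gives another solution with the same $a$ and $\beta$.
\end{rem}

\section{The Cauchy Problem}\label{sec:cauchy}
We now let $I=[0,T)$. The first theorem shows that the shape and the strength of the initial sheet cannot be prescribed independently.

\begin{theorem}[Regularity up to the Initial Time]\label{thm:initial}
Let $(\Sh,\uu^\pm,p^\pm)$ be a classical vortex sheet on $[0,T)$. Suppose that $\Sigma_0$ is of class $\mathrm C^\infty$ near $x_0$ and that $a<\beta$ at $q_0=(0,x_0)$. Then $q_0$ is regular. In particular, $\uu^\pm(0,\cdot)$ are smooth up to $\Sigma_0$ near $x_0$.

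Suppose moreover that, in the coordinate box of size $1/K$ at $q_0$, we have $a\leq-1/K$ and the norms of $\eta$ in $\mathrm C^{2,\alpha}$ and of $\uu^\pm$ in $\mathrm C^{1,\alpha}$ are at most $K$. Then each $|\partial_x^\gamma\ww^\pm(q_0)|$ is bounded in terms of $\gamma,K,\alpha,\rho_\pm,\mathbf g$ and $\Sigma_0$.
\end{theorem}

\begin{proof}
We take all norms over $\{t\geq0\}$ and choose all $q_\nu$ in this half-space. The paraproducts and multipliers act only in $x$, so Lemma \ref{lem:freeze} and Proposition \ref{prop:reduction} are unchanged.

Choose the cut-off $\chi$ so that $\zeta^0:=\chi\,\nabla_x\eta(0,\cdot)$ is smooth. Let $h^0$ be defined by \eqref{eq:defh} with $\zeta^0$ in place of $\zeta$. Then $h^0$, $Xh^0$ and $Yh^0$ are $\OO_\sigma$ for all $\sigma$. So $h-h^0$ satisfies \eqref{eq:model} in $\{t>0\}$ with $f_i=\OO_{s+1+\varepsilon}$. It vanishes at $t=0$, and its extension by zero belongs to $\mathrm H^1(\R^3)$.

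The half-space version of Lemma \ref{lem:model} thus applies to $h-h^0$. Case (a) of Theorem \ref{thm:main} uses only \eqref{eq:energy} and Lemma \ref{lem:model}(a), so its proof goes through at all points near $q_0$.

Under the additional assumptions, Lemma \ref{lem:model}(a) applies to all packets in the box, with $\delta$ independent of the solution. The cut-offs, and the constants in each of the finitely many steps needed for a given $\gamma$, then depend only on the listed quantities.
\end{proof}

For the last result, let $\Sigma_0\subset\R^3$ be a smooth, compact and connected surface without boundary. For $\Gamma\in\mathrm C^\infty(\Sigma_0)$, we define, away from $\Sigma_0$,
\[
\uu_\Gamma(\mathbf x):=\nabla\int_{\Sigma_0}\frac{\nn(\mathbf y)\cdot(\mathbf x-\mathbf y)}{4\pi|\mathbf x-\mathbf y|^3}\,\Gamma(\mathbf y)\,\mathrm d\mathscr H^2(\mathbf y).
\]
By classical potential theory, $\uu_\Gamma$ is smooth up to $\Sigma_0$ from both sides, depends continuously on $\Gamma$ in this sense, and has the jump $\jj=\nabla_\tau\Gamma$. It is the divergence-free $\mathscr{CM}^\infty$-field of finite energy with vorticity $\nn\times\nabla_\tau\Gamma\,\mathscr H^2\llcorner\Sigma_0$.

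\begin{theorem}[Non-Existence for Generic Smooth Data]\label{thm:generic}
Let $\rho_\pm=1$. Let $\mathcal E$ be the set of $\Gamma\in\mathrm C^\infty(\Sigma_0)$ for which a classical vortex sheet with initial data $(\Sigma_0,\uu_\Gamma)$ exists, for some $\alpha$, some $T>0$ and some neighbourhood $\Omega$ of $\Sigma_0$. Then $\mathcal E$ is meagre in $\mathrm C^\infty(\Sigma_0)$.
\end{theorem}

\begin{proof}
By \eqref{eq:equaldensity}, the initial value of $a$ is $-\jj\cdot S\nn$, which is determined by $\Gamma$. Let $\mathcal U$ be the open set of those $\Gamma$ for which it is negative somewhere.

\emph{Step 1. The set $\mathcal U$ is dense.} Let $\mathbf x_0$ be a maximum point of $\Gamma$. Subtracting a small multiple of $|\mathbf x-\mathbf x_0|^2$, we may assume that it is non-degenerate. Then $\jj=\nabla_\tau\Gamma$ takes all directions arbitrarily close to $\mathbf x_0$. So $\Gamma\in\mathcal U$, provided that the tangential part of $S\nn$ does not vanish at $\mathbf x_0$.

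If it vanishes, fix a unit tangent vector $\boldsymbol\tau$ at $\mathbf x_0$. Apply $\partial_{\boldsymbol\tau}\partial_{\nn(\mathbf x_0)}$ to the kernel in $\uu_\Gamma$ at $\mathbf x=\mathbf x_0$. As $\mathbf y\in\Sigma_0$ tends to $\mathbf x_0$ in the direction $\boldsymbol\tau$, the modulus of the result is asymptotic to $\frac3{4\pi}|\mathbf x_0-\mathbf y|^{-4}$. Hence a small bump added to $\Gamma$ near a suitable $\mathbf y\neq\mathbf x_0$ makes $\boldsymbol\tau\cdot S\nn$ non-zero at $\mathbf x_0$. It does not change $\Gamma$ near $\mathbf x_0$.

\emph{Step 2. The set $\mathcal E\cap\mathcal U$ is meagre.} Fix a countable dense set of points $\mathbf x_i\in\Sigma_0$, with coordinates adapted to their tangent planes. If $\Gamma\in\mathcal E\cap\mathcal U$, then the corresponding solution satisfies the quantitative assumptions of Theorem \ref{thm:initial} at some $\mathbf x_i$, with some $K\in\mathbb N$ and with $\alpha=1/K$. Since $\nabla_\tau\Gamma=\ww^+-\ww^-$ at $t=0$, the function $\Gamma$ belongs to a set
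\[
\{\Gamma\colon|\partial^\gamma\Gamma(\mathbf x_i)|\leq C_{i,K,\gamma}\ \text{ for all }|\gamma|\geq1\}
\]
with constants independent of $\Gamma$. Each of these countably many sets is closed. Each has empty interior, because a basic neighbourhood in $\mathrm C^\infty(\Sigma_0)$ restricts only finitely many derivatives.

By Step 1, the complement of $\mathcal U$ is nowhere dense. Hence $\mathcal E$ is meagre.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABZ} T. Alazard, N. Burq and C. Zuily, On the Cauchy problem for gravity water waves, \emph{Invent. Math.} 198 (2014).
\bibitem{AM} T. Alazard and G. M\'etivier, Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves, \emph{Comm. Partial Differential Equations} 34 (2009).
\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
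\bibitem{Bony} J.-M. Bony, Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires, \emph{Ann. Sci. \'Ecole Norm. Sup.} 14 (1981).
\bibitem{CaflischOrellana} R. E. Caflisch and O. F. Orellana, Singular solutions and ill-posedness for the evolution of vortex sheets, \emph{SIAM J. Math. Anal.} 20 (1989).
\bibitem{CGT} G.-Q. Chen, F. Gmeineder and M. Torres, Curl-measure fields, the generalized Stokes theorem and vorticity fluxes, arXiv preprint, September 2025.
\bibitem{DuchonRobert} J. Duchon and R. Robert, Global vortex sheet solutions of Euler equations in the plane, \emph{J. Differential Equations} 73 (1988).
\bibitem{Ebin} D. G. Ebin, Ill-posedness of the Rayleigh--Taylor and Helmholtz problems for incompressible fluids, \emph{Comm. Partial Differential Equations} 13 (1988).
\bibitem{EFM} A. Enciso, A. J. Fern\'andez and D. Meyer, Vortex-sheet desingularization for three-dimensional ideal fluids, arXiv:2607.19233.
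\bibitem{FollandStein} G. B. Folland and E. M. Stein, Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg group, \emph{Comm. Pure Appl. Math.} 27 (1974).
\bibitem{Grushin} V. V. Grushin, On a class of hypoelliptic operators, \emph{Mat. Sb.} 83 (1970).
\bibitem{Hormander75} L. H\"ormander, A class of hypoelliptic pseudodifferential operators with double characteristics, \emph{Math. Ann.} 217 (1975).
\bibitem{Hormander3} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.
\bibitem{KamotskiLebeau} V. Kamotski and G. Lebeau, On 2D Rayleigh--Taylor instabilities, \emph{Asymptot. Anal.} 42 (2005).
\bibitem{Lebeau} G. Lebeau, R\'egularit\'e du probl\`eme de Kelvin--Helmholtz pour l'\'equation d'Euler 2d, \emph{ESAIM Control Optim. Calc. Var.} 8 (2002).
\bibitem{Metivier} G. M\'etivier, \emph{Para-differential Calculus and Applications to the Cauchy Problem for Nonlinear Systems}, Edizioni della Normale, 2008.
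\bibitem{NolanTorres} C. Nolan and M. Torres, On the tangential traces of curl-measure fields, arXiv:2605.23185.
\bibitem{Strichartz} R. S. Strichartz, $L^p$ harmonic analysis and Radon transforms on the Heisenberg group, \emph{J. Funct. Anal.} 96 (1991).
\bibitem{SSBF} C. Sulem, P.-L. Sulem, C. Bardos and U. Frisch, Finite time analyticity for the two and three dimensional Kelvin--Helmholtz instability, \emph{Comm. Math. Phys.} 80 (1981).
\bibitem{Thorpe} S. A. Thorpe, Experiments on the instability of stratified shear flows: immiscible fluids, \emph{J. Fluid Mech.} 39 (1969).
\bibitem{Wu} S. Wu, Mathematical analysis of vortex sheets, \emph{Comm. Pure Appl. Math.} 59 (2006).
\bibitem{Xu} C.-J. Xu, Hypoellipticity of nonlinear second order partial differential equations, \emph{J. Partial Differential Equations} 1 (1988).
\end{thebibliography}

\end{document}
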